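\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}

\title{Crossing probability and relaxation spectrum\\ of critical directed percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The crossing probability in the time direction is studied rigorously for critical bond directed percolation in $1+1$ dimensions, on a system of width $L$ with free or periodic boundary conditions. No scaling hypothesis is made: time is measured in units of the relaxation time $\tau(L)$. All the discrete derivatives of the crossing probability with respect to $s=t/\tau(L)$ are bounded uniformly in $L$. Every subsequential scaling limit is infinitely differentiable and has a complete asymptotic expansion over a discrete set of decay rates, as for a random walk between absorbing walls. The $k$th relaxation rate is of order $n/\tau(L/n)$ with $n=1+\ln k$, which is an anisotropic form of Cardy's law for the density of states. The same rate governs the probability of $n$ disjoint crossing clusters. Any fixed positive initial density gives the same crossing probability up to $O(1/\tau(L))$. The uniqueness of the limit is not proved.
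\end{abstract}

\section{Introduction}

For isotropic percolation in two dimensions, the {\it critical crossing probability} of a rectangle is well understood. It was measured by Langlands {\it et al.}~\cite{langlands} and calculated by Cardy~\cite{cardy}, whose formula was proved on the triangular lattice by Smirnov~\cite{smirnov}. A weak anisotropy can be absorbed in a rescaling of the lengths~\cite{turban02,dkkmo}.

Much less is known for {\it directed percolation}, where conformal methods are not available. Turban~\cite{turban02} found by Monte Carlo simulations that the probability to cross a system of width $L$ up to time $t$ is a scale-invariant function of $r=L^z/t$, with $z\simeq1.58$. Up to a metric factor this function is the same for the site and bond problems, and it does not depend on the initial density. He obtained an analytical description, in the form of an eigenvalue expansion, only for a random walk with absorbing boundaries. In a sequel~\cite{turban03} he discussed the leading exponential decay and, adapting an argument of Aizenman~\cite{aizenman}, conjectured that $n$ clusters cross with probability $\exp(-{\rm const}\,n^{1+z}t/L^z)$. The spectrum of the transfer matrix has been examined through scaling arguments and numerically~\cite{henkel,harada}. For field theories with anisotropic scaling, a growth law for the density of states was derived in ref.~\cite{gtt} from an assumed duality between high and low temperatures.

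On the rigorous side, Durrett, Schonmann and Tanaka~\cite{dst} gave polynomial bounds on the lifetime of the critical contact process on a segment. The closest result is the {\it box-crossing property} of Duminil-Copin, Tassion and Teixeira~\cite{dtt}, later used by Sakai~\cite{sakai} to study hyperscaling. It keeps the crossing probability away from $0$ and $1$ for boxes of a suitable shape. To our knowledge, neither the differentiability of the scaling function nor the structure of the spectrum behind it has been established.

In this paper we prove, for the bond problem, that the crossing probability has the structure which ref.~\cite{turban02} exhibits for the random walk. The role of $L^z$ is played by the relaxation time $\tau(L)$, so that the existence of $z$ need not be assumed. We first obtain the leading decay with an error uniform in $L$, eq.~(\ref{e-lead}), and the conjectured law for $n$ clusters, eq.~(\ref{e-Pn}). Then we determine the order of magnitude of each of the first $e^{cL}$ relaxation rates, eq.~(\ref{e-weyl}). Next we study the insertion of a thin time layer. This leads to the main results: uniform bounds on all the derivatives of the crossing probability, eq.~(\ref{e-smooth}), and the eigenvalue expansion of its scaling limits, eq.~(\ref{e-exp}). We end with the irrelevance of the initial density, eq.~(\ref{e-rho}).

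\section{Box crossings}

The sites $(x,t)$ have coordinates which are both in $\mathbb Z$ or both in $\mathbb Z+1/2$. The bonds from $(x,t)$ to $(x\pm1/2,t+1/2)$ are independently open with probability $p_{\rm c}$. With free boundary conditions (FBC) we keep the sites with $0<x\le L$. With periodic boundary conditions (PBC) $x$ is taken modulo $L$.

A {\it path} is always open and directed, and is viewed as the graph of a continuous function $x(t)$. Its {\it duration} and {\it extent} are the lengths of its projections on the time and space axes. Two paths which exchange their order share a site. We use the FKG and BK inequalities~\cite{grimmett} and the invariance under time reversal. The width $L$ exceeds a fixed constant. Positive constants $c$, $C$ may change from line to line and depend on no variable unless it is shown as a subscript, and $X\asymp Y$ means $cY\le X\le CY$. Lengths are rounded to the lattice and heights to integers, which affects only the constants.

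Let $V(l,t)$ and $H(l,t)$ be the probabilities that a box of width $l$ and height $t$ is crossed from bottom to top and from left to right. Theorem~1.3 of ref.~\cite{dtt} states that there is a width $w=w(t)$ such that, for large $t$,
\begin{equation}
c\le H(3w,t)\le H(w,3t)\le1-c\,,\qquad c\le V(w,3t)\le V(3w,t)\le1-c\,.
\label{e-box}
\end{equation}
We set $w(t)=1$ for the remaining small $t$. The rest of this section collects consequences of~(\ref{e-box}), obtained by the methods of ref.~\cite{dtt}.

Disjoint boxes are independent, hence
\begin{equation}
H(kw(t),3t)\le Ce^{-ck}\,,\qquad V(3w(t),kt)\le Ce^{-ck}\,.
\label{e-tail}
\end{equation}
Comparing with the lower bounds in~(\ref{e-box}) at another height $t'$, one finds $w(t')\le Cw(t)$ for $t'\le3t$ and $w(t')\ge3w(t)$ for $t'\ge Ct$. Thus there are exponents $0<a\le b$ with
\begin{equation}
c\,(t'/t)^a\le w(t')/w(t)\le C\,(t'/t)^b\,,\qquad t'\ge t\,.
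\label{e-reg}
\end{equation}

Crossings can be glued in two ways. A box which is crossed in both horizontal directions is a {\it junction}: given any two vertical crossings, the start of the first is connected to the end of the second. Indeed, either they meet, or one of the two horizontal crossings visits them in the required order. Overlapping vertical crossings are glued by junctions, and FKG gives $V(w,kt)\ge c^k$. Left-right crossings of $[0,3w]\times[0,t]$ and $[2w,5w]\times[t,2t]$ are glued by a vertical crossing of $[2w,3w]\times[0,2t]$, which gives $H(kw,kt)\ge c^k$.

Fix $K\ge1$ and let $t\ge C_K$. For a box whose width and height are within a factor $K$ of $w(t)$ and $t$:
\begin{itemize}
\item[(i)] a crossing in any prescribed direction (up, right or left) has probability at least $c_K$;
\item[(ii)] with probability at least $c_K$ the box is {\it quiet}, i.e., it contains no path of duration $t/K$ or extent $w(t)/K$.
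\end{itemize}
Since $K$ is arbitrary, the thresholds in (ii) may be any fixed fractions of the sides.

To prove (ii), use~(\ref{e-reg}) to choose $t'\ge c_Kt$ with $2t'\le t/K$ and $2w'\le w(t)/K$, where $w'=w(t')$. Place boxes $w'\times3t'$ and $3w'\times t'$ on a grid of mesh $w'/2\times t'/2$. A path of duration $2t'$ or extent $2w'$ crosses one of the former horizontally or one of the latter vertically. At most $C_K$ boxes are involved, so (\ref{e-box}) and FKG give (ii).

For (i) we first show that one may take $b<1$. Let $X_t$ be the rightmost point reached at time $t$ from the half-line $x\le0$. Gluing gives $\Prob(X_t\ge w/2)\ge c$, and (ii) applied to $[-2w,w]\times[0,t]$ gives $\Prob(X_t\le-w)\ge c$. With~(\ref{e-tail}) it follows that $\Ex X_t^+\asymp w(t)$. Now $X_{2t}\le X_t+X_t'$, where $X'_t$ is an independent copy of $X_t$, so
\[
\Ex X_{2t}^+\le2\,\Ex X_t^+-c\,w(t)\le(2-c)\,\Ex X_t^+\,.
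\]
Iteration gives $b<1$. Property (i) follows by gluing boxes of scale $\delta t$, with $\delta$ small depending on $K$. In the horizontal case $C_K\delta^{-b}$ steps suffice, and they take a time $C_K\delta^{1-b}t\le t/K$.

Finally, surround a segment of a row by disjoint half-annuli at geometrically increasing scales. By (ii) each of them, independently, stops all the paths with probability at least $c$. Hence, for some $\eta>0$ and $1\le h\le t$:
\begin{itemize}
\item[(iii)] the probability that a path from a segment of length $w(h)$ reaches the top or the sides of the box $w(t)\times t$ centred above it is at most $C(h/t)^\eta$.
\end{itemize}
These estimates also hold with PBC for boxes narrower than $L$.

We write $T(l)$ for the first time at which $w(t)\ge l$, and
\[
T=T(L)\,,\qquad \kappa(t)=1+L/w(t)\,.
\]
By~(\ref{e-reg}), $w(T(l))\asymp l$, and $T(l)$ changes by a bounded factor when $l$ does.

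\section{Relaxation time}

For a set $A$ of wet sites at time $0$, let $\Phi_t(A)$ be the set of wet sites at the integer time $t$, and let $\pi_A(t)=\Prob(\Phi_t(A)\ne\emptyset)$. The {\it crossing probability} $\pi(t)$ corresponds to a fully wet initial row. The transfer matrix is $M(A,B)=\Prob(\Phi_1(A)=B)$, restricted to non-empty $A$ and $B$. We use the maximum absolute row sum as a norm, so that $\|M^t\|=\pi(t)$.

The eigenvalues $\mu_k$ of $M$ may be complex. Counted with algebraic multiplicity, they define the {\it relaxation rates} $E_k=-\ln|\mu_k|$, with $E_1\le E_2\le\cdots$, and the {\it relaxation time} $\tau=\tau(L)=1/E_1$. All the results below hold for both boundary conditions.

Covering the system with quiet boxes gives $\pi(sT)\le1-c_s$ for fixed $s>0$ and large $L$, and gluing gives $\pi(kT)\ge c^k$. Since $\pi(t+u)\le\pi(t)\pi(u)$ and $\pi(t)^{1/t}\to e^{-1/\tau}$, we obtain the first of the two relations
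\begin{equation}
\tau(L)\asymp T(L)\,,\qquad 1-\pi(t)\le Ce^{-cL/w(t)}\,.
\label{e-tau}
\end{equation}
The second follows by placing independent boxes $w(t)\times t$ side by side.

For a slab of height $T$ spanning the system, there is an increasing event $G$, with $\Prob(G)\ge c$, on which the slab is a junction. For FBC this follows from (i). For PBC we ask for a vertical crossing $\beta$ of $[0,L/2]\times[0,T]$ and, in each half of the time interval, for a path whose lift to the plane runs from $x=0$ to $x=3L/2$. Such a path is glued from a bounded number of crossings of narrow boxes. If a vertical crossing $\gamma$ avoids $\beta$ in one half, it has there a lift between $\beta$ and $\beta+L$, and the winding path visits $\beta$, $\gamma$ and $\beta+L$ in this order. In all cases the start of $\gamma$ is connected to the midpoint of $\beta$, which is connected to the end of $\gamma$. So the slab is a junction.

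With a junction between the times $u$ and $u+T\le t$, FKG gives
\begin{equation}
\Prob\big(A\times\{0\}\to B\times\{t\}\big)\ge c\,\pi_A(u+T)\;\Prob\big(\mbox{row }u\to B\times\{t\}\big)\,.
\label{e-glue}
\end{equation}
In particular $\pi(t+2T)\ge c\,\pi(t)$ for all $t$.

Let $G$ now refer to the slab $[T,2T]$, and condition on a configuration of this slab belonging to $G$. Let $Y$ be the set of sites of row $T$ which are connected to row $2T$. The set $\Phi_{2T}(A)$ is empty if $A$ does not reach $Y$, and otherwise takes a value independent of $A$. Applying~(\ref{e-glue}) to $A$ and $Y$ in the lower slab, and averaging over the upper one, we find
\[
M^{2T}(A,B)\ge c\,\pi_A(T)\,\nu(B)\,,\qquad \nu(B)=\Prob\big(G,\ \Phi_{2T}(\mbox{full row})=B\big)\,.
\]
By FKG, $\sum_B\nu(B)\pi_B(u)\ge c\,\pi(2T+u)\ge c\,\pi(u)$ for all $u\ge0$.

These are the two conditions of Champagnat and Villemonais~\cite{cv}, here with constants independent of $L$. We recall their argument. Conditioned on survival up to time $t$, the process is an inhomogeneous Markov chain. A step of length $2T$ which ends at time $t-u$ has the kernel
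\[
\frac{M^{2T}(A,B)\,\pi_B(u)}{\pi_A(2T+u)}\ge c\,\frac{\nu(B)\,\pi_B(u)}{\pi(u)}\,,
\]
because $\pi_A(2T+u)\le\pi_A(T)\pi(u)$. The right-hand side does not depend on $A$ and has total mass at least $c$. Each step therefore contracts the total variation distance by a factor $1-c$.

Let $\alpha$ be a normalized non-negative left eigenvector of $M$ for the Perron eigenvalue $e^{-1/\tau}$. It is invariant under the conditioned evolution, so $M^t(A,\cdot)/\pi_A(t)$ is within $Ce^{-ct/\tau}$ of $\alpha$. Consequently $g_A(t)=e^{t/\tau}\pi_A(t)$ satisfies $g_A(t+u)/g_A(t)=1+O(e^{-ct/\tau})$ for $u\le T$. It is thus bounded and converges exponentially, uniformly in $A$, and $e^{t/\tau}M^t$ is within $Ce^{-ct/\tau}$ of a fixed matrix of rank one. For the full row the limit of $g_A$ is bounded below, since $\pi(kT)\ge c^k$. We conclude that, uniformly in $L$ and $t$,
\begin{equation}
\pi(t)={\cal A}_L\,e^{-t/\tau}\left[1+O(e^{-ct/\tau})\right],\qquad {\cal A}_L\asymp1\,,\qquad E_2\ge(1+c)E_1\,.
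\label{e-lead}
\end{equation}

\section{Spanning clusters}

Let $N(t)$ be the maximal number of site-disjoint paths from row $0$ to row $t$. For $C\le t\le T$, property (iii) allows us to cut row $0$ into $m\le C\kappa(t)$ segments, each connected to row $t$ with probability at most $1/8$. By BK, a family of disjoint crossings with $k_i$ members starting from the $i$th segment exists with probability at most $8^{-\sum k_i}$. Summing over the $k_i$ gives $\Ex\,4^{N}\le2^m$, that is
\begin{equation}
\Ex\,4^{N(t)}\le e^{C\kappa(t)}\,,\qquad \Ex N(t)\le C\kappa(t)\,.
\label{e-N}
\end{equation}
This extends to all $t\ge1$, since $N(t)\le L$ and $N(t)$ is non-increasing.

The cluster of a source is the set of sites which it wets. Let $P_n(t)$ be the probability that there are $n$ sources whose clusters reach row $t$ and are pairwise disjoint up to that time.

For a lower bound we follow Aizenman~\cite{aizenman} and divide the system into $n$ blocks of three columns each. We ask that each middle column be crossed vertically and that no outer column be crossed horizontally. This confines one crossing cluster to each block. By gluing in the middle column, and by covering the outer ones with overlapping quiet boxes, the probability is at least $\exp[-Ct/T(L/n)]$ per block.

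For an upper bound take $u=T(KL/n)$. By~(\ref{e-N}),
\[
\Prob(N(u)\ge n)\le4^{-n}e^{C(1+n/K)}\le2^{-n}
\]
when $K$ is a large constant and $n$ is large. Successive slabs of height $u$ are independent, so $P_n(t)\le2^{-n\lfloor t/u\rfloor}$. For bounded $n$ we use $P_n\le\pi$ and~(\ref{e-lead}). Altogether,
\begin{equation}
-\ln P_n(t)\asymp\frac{n\,t}{\tau(L/n)}\,,\qquad 1\le n\le cL\,,\quad t\ge C\tau(L/n)\,.
\label{e-Pn}
\end{equation}
If $\tau(L)\asymp L^z$, the right-hand side is of order $n^{1+z}t/L^z$, the form conjectured in ref.~\cite{turban03}.

\section{Relaxation spectrum}

The matrix $M$ is not symmetric, and we estimate its eigenvalues through the sum
\[
Z(t)=1+\sum_ke^{-tE_k}\,.
\]
The idea is to bound $Z$ from above by the number of values of the random map $\Phi_t$, and from below by the number of its fixed points.

{\it The map $\Phi_t$ takes at most $4^{N(t)}$ values.} Consider FBC first. For a source $x$ which reaches row $t$, let $y_-(x)$ and $y_+(x)$ be the extreme points of $\Phi_t(\{x\})$. Any crossing which ends between them meets a path from $x$ to one of them. Hence $\Phi_t(\{x\})$ is the intersection of $\Phi_t(\mbox{full row})$ with $[y_-(x),y_+(x)]$. By planarity the functions $y_\pm$ are non-decreasing. If $y_-(x)<y_-(x')$, the paths from $x$ to $y_-(x)$ and from $x'$ to $y_-(x')$ are disjoint, since otherwise $x'$ would reach $y_-(x)$. So $y_-$ takes at most $N$ values, and the same is true of $y_+$. There are therefore at most $2N$ distinct non-empty sets $\Phi_t(\{x\})$, and every $\Phi_t(A)$ is a union of them.

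For PBC we lift the configuration to the plane, where $y_\pm(x+L)=y_\pm(x)+L$. Choose one path as above for each value of $y_-$ modulo $L$. These paths and all their translates are disjoint, so they project to disjoint crossings. Each of $y_\pm$ thus jumps at most $N$ times per period, with the same conclusion.

For $B\ne\emptyset$ let $m(B)$ be the probability that $B$ belongs to the range of $\Phi_t$. Then
\begin{equation}
M^t(A,B)\le m(B)\quad\mbox{for all }A\,,\qquad \sum_Bm(B)\le\Ex\,4^{N(t)}\,.
\label{e-m}
\end{equation}
States with $m(B)=0$ give vanishing columns of $M^t$, and can be removed without changing the non-zero eigenvalues. On $L^2(m)$ the Hilbert--Schmidt norm of $M^t$ bounds the eigenvalues through Schur's inequality:
\begin{equation}
\sum_k|\mu_k|^{2t}\le\|M^t\|_{\rm HS}^2=\sum_{A,B}m(A)\,\frac{M^t(A,B)^2}{m(B)}\le\sum_Am(A)\le e^{C\kappa(t)}\,.
\label{e-HS}
\end{equation}
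As $Z$ is non-increasing, $Z(t)\le e^{C\kappa(t)}$ for all $t\ge2$.

In the other direction, $Z(t)\ge1+{\rm Tr}\,M^t$, which is the mean number of sets $A$, the empty one included, such that $\Phi_t(A)=A$. Repeat the configuration of the slab $[0,t]$ periodically in time. For $t\ge C$ and $w(t)\le L/4$, place in the system at least $cL/w(t)$ disjoint blocks, each made of three columns of width $w(t)$. Call a block {\it good} if, in the periodic configuration, its middle column contains a doubly infinite path and its outer columns are never crossed horizontally.

For the first condition it suffices to have vertical crossings in the four time windows $[jt/4,(j+2)t/4]$, $j=0,\dots,3$, and junctions in their overlaps. For the second it suffices that, in the same four windows, the outer columns contain no path of duration $t/4$ or extent $w(t)/2$. Each window is shorter than the period, so (i), (ii) and FKG apply. The blocks are therefore good independently, with probability at least $c$.

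For a good block, consider the sites of row $0$ reached by a path which is infinite in the past and lies in the middle column at all sufficiently early times. This set is non-empty, is contained in the block, and is fixed by $\Phi_t$ because of the periodicity. Unions of such sets are fixed as well, so $g$ good blocks give at least $2^g$ fixed points. Since $\Ex\,2^g\ge(1+c)^{cL/w(t)}$, we have
\begin{equation}
\ln Z(t)\asymp L/w(t)\,,\qquad t\ge C\,,\quad w(t)\le L/4\,.
\label{e-Z}
\end{equation}

Now let $n=1+\ln k\le cL$. With $u=T(KL/n)$ we have $k\,e^{-uE_k}\le Z(u)\le e^{C(1+n/K)}$. Hence $E_k\ge n/(2u)$ when $K$ is a large constant and $n$ is large. For bounded $n$ we use $E_k\ge E_1$ instead. With $t=T(\delta L/n)$ and $\delta$ a small constant, (\ref{e-Z}) gives $Z(t)\ge k+1$, while
\[
Z(t)\le k+e^{-tE_k/2}Z(t/2)\le k+e^{-tE_k/2}e^{Cn}\,.
\]
Hence $E_k\le Cn/t$. Both $u$ and $t$ are of order $\tau(L/n)$, so that
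\begin{equation}
E_k\asymp\frac{n}{\tau(L/n)}\,,\qquad n=1+\ln k\le cL\,.
\label{e-weyl}
\end{equation}

Up to constants, exponentially many rates are thus determined by the lowest rate of narrower systems. If $\tau(L)\asymp L^z$, the number ${\cal N}(E)$ of rates below $E$ satisfies
\[
\ln{\cal N}(E)\asymp(EL^z)^{1/(1+z)}\,,\qquad CL^{-z}\le E\le cL\,.
\]
This is the growth exponent of the anisotropic Cardy formula~\cite{gtt}, obtained here for a non-Hermitian problem and without any duality assumption.

\section{Insertion of a layer}

To control the dependence on $t$, we compare $M^{2t+h}$ with $M^{2t}$ for $h\ll t$. That crossings are insensitive to what happens near a line is known for isotropic percolation from the gluing theorem of Schramm and Smirnov~\cite{ss}. Here we need a quantitative statement, which is uniform in the initial set and concerns the entire microscopic final state.

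Take FBC and three independent configurations: a lower slab $[-t,0]$, a layer $[0,h]$ with $h\ge0$, and an upper slab $[h,h+t]$. Let $\Phi^-$, $\Psi$ and $\Phi^+$ be the corresponding random maps. Choose a time $u\ge1$ with $h\le u\le t$, and let $F$ replace a set by all the sites of the row within distance $w(u)$ of it. We shall show that, for some $\theta>0$ and every $A$,
\begin{equation}
\Prob\big(\Phi^+F\Phi^-(A)\not\subset\Phi^+\Psi\Phi^-(A)\big)\le C\kappa(t)\,(u/t)^{2\theta}\,.
\label{e-thick}
\end{equation}
We may suppose that $t/u$ is large. We may also suppose that $u$ exceeds any fixed constant, since $F$ increases with $u$.

{\it Leftmost routes.} A {\it route} consists of a path across the lower slab starting from $A$, a jump of length at most $w(u)$, and a path across the upper slab. Routes do not involve the layer, and their end points form the set $\Phi^+F\Phi^-(A)$. The pointwise minimum of two routes is a route. Each end point $y$ thus has a leftmost route $\gamma_y$, and $\gamma_{y'}\le\gamma_y$ for $y'<y$. Two leftmost routes which share a site coincide below it.

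Call $\gamma_y$ {\it leading} if it meets no $\gamma_{y'}$ with $y'<y$ in the top half of the upper slab. We shall use three properties.
\begin{itemize}
\item Leading routes are disjoint in this top half. By~(\ref{e-N}) their mean number is at most $C\kappa(t)$.
\item By induction on $y$, every $\gamma_y$ coincides with a leading route below this top half.
\item The event that $\gamma_y$ equals a given $\gamma$ and is leading is determined by the routes lying weakly to the left of $\gamma$. It is therefore independent of the layer and of the bonds strictly to the right of $\gamma$.
\end{itemize}

{\it Slow scales.} Fix an integer $R\ge3$ such that $w(Rt')\ge3w(t')$ for all large $t'$. Let $J$ be the largest integer with $R^{2J}\le t/u$, and put
\[
t_j=R^ju\,,\qquad W_j=Kw(t_j)\,,\qquad 1\le j\le J\,,
\]
where the constant $K\ge2$ is chosen below. Note that $t_J\le\sqrt{ut}$. Consider a route which leaves the lower slab at $x$. It is {\it slow} at scale $j$ if it stays at a distance less than $W_j$ from $x$ during $[-2t_j,0]$ and $[h,h+2t_j]$.

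Let $x_0$ be the point nearest to $x$ in a grid of mesh $w(u)$. A route which is not slow at scale $j$ crosses horizontally one of four boxes of height $2t_j$. They lie just below or just above the layer, on either side of $x_0$, between the distances $W_j/2$ and $3W_j/4$. By~(\ref{e-tail}) such a crossing has probability at most $Ce^{-cK}$, and for fixed $x_0$ the boxes belonging to different $j$ are disjoint. By~(\ref{e-reg}) with $b<1$, the grid has at most $C\kappa(t)R^{2J}$ points. Hence the probability that some route has fewer than $J/2$ slow scales is at most
\begin{equation}
C\kappa(t)\,R^{2J}\,2^J\,(Ce^{-cK})^{J/2}\le C\kappa(t)\,2^{-J}\,,
\label{e-fast}
\end{equation}
provided $K$ is large enough. We now fix $K$.

We must also keep away from the right wall. By (iii), reversed in time, the probability that some route has $x>L-2W_J$ is at most
\begin{equation}
C(t_J/t)^\eta\le C(u/t)^{\eta/2}\,.
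\label{e-wall}
\end{equation}

{\it Detours.} Fix a possible route $\gamma$, with $x\le L-2W_J$, which is slow at scale $j$. Let $U_j$ be the union of the three boxes
\begin{gather*}
[x-W_j,x+2W_j]\times[-2t_j,-t_j]\,,\qquad [x+W_j,x+2W_j]\times[-2t_j,h+2t_j]\,,\\
[x-W_j,x+2W_j]\times[h+t_j,h+2t_j]\,.
\end{gather*}
A {\it detour} is a path in $U_j$, from a site of $\gamma$ in the lower slab to a site of $\gamma$ in the upper slab, whose bonds are all in the layer or strictly to the right of $\gamma$. It lies inside the system.

In an unconditioned configuration of the plane, suppose that the three boxes are crossed rightwards, upwards and leftwards, respectively. After its last contact with $\gamma$, the first crossing meets the second. The second meets the third before the first contact of the latter with $\gamma$. This gives a detour. By (i) and FKG, a detour thus exists with probability at least $c$. The sets $U_j$ are disjoint, so these events are independent for different $j$. They are also independent of the event that $\gamma$ is a leading route.

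Summing over $\gamma$, the probability that some leading route has $x\le L-2W_J$, at least $J/2$ slow scales and no detour is at most
\begin{equation}
C\kappa(t)\,(1-c)^{J/2}\,.
\label{e-det}
\end{equation}
Outside the events estimated in (\ref{e-fast})--(\ref{e-det}), every leading route has a detour. Since $2t_J\le t/2$, every $\gamma_y$ has one too, and $y$ is reached from $A$ by a true path through the layer. As $J\asymp\ln(t/u)$, this proves~(\ref{e-thick}).

{\it Comparison of the two systems.} Let $1\le h\le t$ and $u=\lceil\sqrt{ht}\,\rceil$. We apply~(\ref{e-thick}) twice with the same slabs, once with a layer of thickness $h$ and once with no layer. With no layer, the reverse inclusion always holds. With the layer, it holds unless the layer contains a path of extent larger than $w(u)$. By~(\ref{e-tail}) and~(\ref{e-reg}) this has probability at most
\[
C\kappa(u)\,e^{-cw(u)/w(h)}\le C\kappa(t)\,(t/h)^{1/2}\exp\big[-c(t/h)^{a/2}\big]\,.
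\]
So $\Phi^+\Psi\Phi^-(A)$ and $\Phi^+\Phi^-(A)$ are both equal to $\Phi^+F\Phi^-(A)$, except with probability $C\kappa(t)(h/t)^\theta$.

For PBC, cover the cylinder with a bounded number of free strips of width $L/2$, in such a way that any arc of length $L/8$ lies in one of them. By~(\ref{e-tail}), neither system contains a path of extent $L/8$, except with probability $Ce^{-cL/w(t)}$. The final set of each system is then the union of its final sets in the strips, to which the FBC result applies. For both boundary conditions we obtain
\begin{equation}
\|M^{2t}(M^h-1)\|\le C\kappa(t)\,(h/t)^\theta+Ce^{-cL/w(t)}\,,\qquad 0\le h\le t\,.
\label{e-layer}
\end{equation}

\section{Scaling function}

Equation~(\ref{e-layer}) is only a H\"older estimate with a small exponent. Because it holds in operator norm, it can be improved by iteration. The mechanism is related to the theorems of Beurling and Kato~\cite{beurling,kato}, which deduce the regularity of a semigroup from a norm bound on its increments.

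Put $s=t/\tau$ and $q=1+2/\theta$. For $s\le1$, eqs.~(\ref{e-reg}) and~(\ref{e-tau}) give $\kappa(t)\le C/s$ and $L/w(t)\ge cs^{-a}$. Let $s\le\delta$, a small constant, and $1\le h\le\tau s^q$. Then $h/t\le s^{q-1}$, and (\ref{e-layer}) at time $\lfloor t/2\rfloor$ gives
\[
\|M^t(M^h-1)\|\le Cs+C\exp(-cs^{-a})\le2^{-q-1}\,.
\]
Define $d(t)=\|M^t(M-1)\|$, which is non-increasing and at most $2$. Take $\ell=\lceil\tau s^q\rceil$ in the identity
\[
\ell\,(M-1)=(M^\ell-1)-(M-1)\sum_{h=1}^{\ell-1}(M^h-1)\,,
\]
and multiply by $M^{2t}$. This yields
\[
d(2t)\le2/\ell+2^{-q-1}d(t)\,,\qquad 1\le t\le\delta\tau\,.
\]
Thus $D(t)=\tau(t/\tau)^qd(t)$ satisfies $D(2t)\le2^{q+1}+D(t)/2$. Since $D(1)\le2$, we have $D\le2^{q+2}$ at all the powers of two up to $\delta\tau$. By the monotonicity of $d$,
\begin{equation}
d(t)\le\frac C\tau\left(\frac\tau t\right)^{q},\qquad 1\le t\le\tau\,.
\label{e-d}
\end{equation}

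Higher differences follow by sharing the time among the factors: $\|M^t(M-1)^j\|\le d(\lfloor t/j\rfloor)^j$. For $t<j$ the bound $d\le2$ is sufficient. For $t>\tau$ we first extract the factor $\|M^{t-\lfloor\tau\rfloor}\|\le Ce^{-s}$ given by~(\ref{e-lead}). With $\Delta\pi(t)=\pi(t+1)-\pi(t)$ we obtain, for all $j\ge1$ and $t\ge1$ and uniformly in $L$,
\begin{equation}
\tau^j\,|\Delta^j\pi(t)|\le\left[Cj\left(1+\frac1s\right)\right]^{qj}e^{-s}\,,\qquad s=\frac t{\tau(L)}\,.
\label{e-smooth}
\end{equation}

By the Arzel\`a--Ascoli theorem, every sequence $L\to\infty$ has a subsequence along which
\begin{equation}
\tau^j\Delta^j\pi(\lfloor s\tau\rfloor)\longrightarrow f^{(j)}(s)\qquad\mbox{for all }j\ge0\,,
\label{e-lim}
\end{equation}
locally uniformly in $s>0$. {\it The scaling function $f$ is infinitely differentiable}, and by~(\ref{e-smooth}) it belongs to the Gevrey class of order $q$. For $j=1$, eq.~(\ref{e-lim}) is a local limit theorem for the extinction time.

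Equation~(\ref{e-tau}) and the bounds preceding it give $0<f<1$ and $f(0+)=1$. Since $f(s+s')\le f(s)f(s')$, the function is strictly decreasing. By~(\ref{e-weyl}) and~(\ref{e-reg}), we may extract further so that each $\tau E_k$ converges to a finite limit $\epsilon_k$, with
\begin{equation}
1=\epsilon_1<\epsilon_2\le\cdots\,,\qquad c\,(1+\ln k)^{1+1/b}\le\epsilon_k\le C\,(1+\ln k)^{1+1/a}\,.
\label{e-eps}
\end{equation}

It remains to show that these rates describe $f$. For non-normal matrices of growing size, this requires more than a knowledge of the eigenvalues. We factorize $M^{2t}$ as
\[
\ell^\infty\longrightarrow L^2(m)\stackrel{M^t}{\longrightarrow}L^2(m)\stackrel{M^t}{\longrightarrow}\ell^\infty\,.
\]
By~(\ref{e-m}) the first map has norm at most $e^{C\kappa(t)}$. The last has norm at most $1$, since $|M^tv(A)|^2\le\sum_Bm(B)|v(B)|^2$. By~(\ref{e-HS}) the $i$th singular value of the middle one is at most $e^{C\kappa(t)}/\sqrt i$. Hence $M^{\lfloor s\tau\rfloor}$ is within $C_s/\sqrt i$ of a matrix of rank at most $i$, uniformly in large $L$.

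Fix a free ultrafilter on the subsequence and form the ultraproduct of the spaces $\ell^\infty$~\cite{heinrich}. This is the Banach space of bounded sequences $(v_L)$ of complex functions, with the norm $\lim\|v_L\|_\infty$ taken along the ultrafilter and null sequences identified with $0$. Let $S(s)$ act on the component $L$ as $M^{\lfloor s\tau\rfloor}$. By~(\ref{e-d}), $S$ is a norm-continuous semigroup of contractions for $s>0$. Each $S(s)$ is compact, being within $C_s/\sqrt i$ of an operator of rank at most $i$. The value $f(s)$ is obtained by applying $S(s)$ to the constant function $1$ and evaluating on the full row.

Take a circle $|\zeta|=\sigma>0$ which avoids the spectrum of $S(1)$. The spectral subspace for $|\zeta|>\sigma$ is finite-dimensional. Both it and the complementary spectral subspace are invariant under all the $S(s)$. On the latter, $\|S(s)\|=O(\sigma^s)$. On the former, $S(1)$ is invertible and $S(s)=S(s+1)S(1)^{-1}$ tends to the identity as $s\to0$. Hence $S(s)=e^{-s\Lambda}$ there, for some matrix $\Lambda$.

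On the circle, the resolvents of $M^{\lfloor\tau\rfloor}$ are uniformly bounded for a set of $L$ in the ultrafilter. Otherwise approximate eigenvectors would produce an eigenvalue of $S(1)$ on it. The spectral projection of $S(1)$ is therefore the ultraproduct of those of $M^{\lfloor\tau\rfloor}$, and its rank is the limit of their ranks. Since $\sigma$ is arbitrary outside a discrete subset of $(0,\infty)$, the real parts of the eigenvalues of $\Lambda$ are the $\epsilon_k$ below $-\ln\sigma$, with their multiplicities.

Putting $\Lambda$ in Jordan form, we conclude that {\it there are complex rates $\lambda_k$, with ${\rm Re}\,\lambda_k=\epsilon_k$, and polynomials $Q_k$ such that, for every $E>0$,}
\begin{equation}
f(s)=\sum_{k:\ \epsilon_k\le E}Q_k(s)\,e^{-\lambda_ks}+O(e^{-Es})\,,\qquad s\to\infty\,.
\label{e-exp}
\end{equation}
The sum is finite by~(\ref{e-eps}). By~(\ref{e-lead}), $\lambda_1=1$ and $Q_1$ is a positive constant.

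This is the counterpart, for the interacting problem, of the random-walk series of ref.~\cite{turban02}. The spectra are very different, however. The rates grow as $k^2$ for the walk, and only as a power of $\ln k$ for directed percolation.

\section{Initial state}

We first note that $|\Delta\pi(t)|\le C/\tau$ for all $t\ge0$. For $s\ge1$ this is contained in~(\ref{e-smooth}), and for $t=0$ it follows from~(\ref{e-tau}). For $0<s<1$ take $\ell=\lceil\tau s^{2q}\rceil\le t$. Then (\ref{e-tau}) and~(\ref{e-smooth}) give
\[
|\Delta\pi(t)|\le\frac{1-\pi(2t)}\ell+(\ell-1)\max_{t'\ge t}|\Delta^2\pi(t')|\le\frac C\tau\left[s^{-2q}\exp(-cs^{-a})+1\right]\le\frac C\tau\,.
\]

Let the initial sites now be wet independently with probability $\rho>0$, and let $\pi^\rho(t)$ be the corresponding crossing probability. Write $n_t$ for the number of wet sites at time $t$ when the initial row is full. By time reversal, $n_t$ has the law of the number of sources connected to row $t$, so
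\[
\pi^\rho(t)=1-\Ex\,(1-\rho)^{n_t}\,.
\]
Take $u=\lceil C\rho^{-1/\eta}\rceil$. We may suppose $u\le c\tau$, since the bound below is otherwise trivial. By (iii), a single site then survives for a time $u$ with probability at most $\rho$. By FKG, $n$ given sites all die within that time with probability at least $(1-\rho)^n$. It follows that $\pi(t+u)\le\pi^\rho(t)\le\pi(t)$, and therefore
\begin{equation}
0\le\pi(t)-\pi^\rho(t)\le\frac{C\rho^{-1/\eta}}{\tau(L)}\qquad\mbox{for all }t\,.
\label{e-rho}
\end{equation}
Every positive density thus leads to the same scaling function, as observed in refs.~\cite{turban02,turban03}. If $\tau(L)\asymp L^z$, the correction is $O(L^{-z})$.

\section{Final remarks}

Equations (\ref{e-lead}), (\ref{e-Pn}), (\ref{e-weyl}), (\ref{e-smooth}) and~(\ref{e-rho}) hold for every large $L$, whereas (\ref{e-lim}) and~(\ref{e-exp}) concern subsequences. Suppose that, as the simulations indicate, the crossing probability converges at fixed $r=L^z/t$ to a function which takes some value in $(0,1)$. Then (\ref{e-tau}) and~(\ref{e-lead}) force $\tau(L)\asymp L^z$. The limit is $f({\rm const}/r)$ and has all the properties found above, the non-universal metric factor being absorbed in $\tau$.

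We have not proved that the limit is unique, that $z$ exists, or that the site and bond problems share the same function. We have treated the bond problem only, because it is the one for which~(\ref{e-box}) is stated. The expansion~(\ref{e-exp}) is asymptotic, and some of its amplitudes may vanish. It would be interesting to know whether it converges and whether $f$ is analytic, as Cardy's function is.

\end{document}
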